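\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\al}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Noncollision singularities for power-law and Coulomb forces]{Noncollision singularities and super-hyperbolic orbits for power-law and Coulomb forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct noncollision singularities and super-hyperbolic orbits in the planar $N$-body problem with pair potentials homogeneous of degree $-\al$, for every $0<\al<2$, every $N\geq5$ and suitable masses. The range of $\al$ is sharp. The forces may be gravitational or electrostatic. In particular, a classical molecule made of two heavy, highly charged nuclei and at least three electrons can reach infinite size in finite time without a collision. Four bodies suffice for a noncollision singularity when $1<\al<2$ in the gravitational case, and for all $0<\al<2$ in the electrostatic case. The proof uses no numerical computation.
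\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we determine the exponents for which a power-law force can drive point particles to infinity in finite time. We consider
\begin{equation}\label{EqN}
m_i\ddot Q_i=\sum_{j\neq i}k_{ij}f(Q_i-Q_j),\qquad f(x)=-\frac{x}{|x|^{\al+2}},\qquad Q_1,\dots,Q_N\in\mathbb C,
\end{equation}
where $\al>0$, $m_i>0$, and the couplings $k_{ij}=k_{ji}$ are real. The system is \emph{gravitational} if $k_{ij}=m_im_j$, and \emph{electrostatic} if $k_{ij}=-e_ie_j$ for some charges $e_i$. For $\al=1$ these are the laws of Newton and Coulomb. Let $\operatorname{diam}Q=\max_{i,j}|Q_i-Q_j|$. A collision-free solution on $[0,t_\infty)$ is a \emph{noncollision singularity} if $t_\infty<\infty$ and $\operatorname{diam}Q(t)\to\infty$. It is \emph{super-hyperbolic} if $t_\infty=\infty$ and $\operatorname{diam}Q(t)/t\to\infty$.

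For Newtonian gravity, the existence of noncollision singularities was Painlev\'e's conjecture. After the collinear example of Mather and McGehee \cite{MM}, which has regularized double collisions, it was proved by Xia \cite{Xi} for five bodies in space, by Gerver \cite{G1} for many bodies in the plane, and by Xue \cite{Xu} for four bodies; see also \cite{GHX}. Super-hyperbolic orbits appear as one alternative in a theorem of Marchal and Saari \cite{MS}. They were constructed with double collisions in \cite{SX}, and without collisions by Huang and Xue \cite{HX}.

The results in the opposite direction are known in greater generality. Collisions have measure zero for a class of potentials that includes the electrostatic ones \cite{FK}. Noncollision singularities of four bodies have measure zero for all $0<\al<2$; see \cite{K,Q} and the references in \cite{Q}. To our knowledge, however, no noncollision singularity or super-hyperbolic orbit of \eqref{EqN} was known for any $\al\neq1$, nor for Coulomb's law.

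There is one obvious obstruction. If $H$ is the total energy and $T$ the kinetic energy, then
\begin{equation}\label{EqLJ}
\frac{d^2}{dt^2}\sum m_i|Q_i|^2=2\al H+(4-2\al)T.
\end{equation}
For $\al\geq2$ this gives $\operatorname{diam}Q=O(1+t)$, which excludes both kinds of solutions. We show that both occur for every smaller positive exponent.

\subsection{The configuration}
The \emph{five-body model} consists of two \emph{centers} of mass $1-\mu$ and three identical \emph{satellites} of mass $\mu$. The coupling between a center and a satellite is $\mu(1-\mu)$, and that between two satellites is $\mu\kappa$. The coupling between the centers is arbitrary.

In our solutions each center carries one satellite. These two binaries, called the \emph{ends}, recede from each other nearly along the real axis. The third satellite, called the \emph{messenger}, shuttles between them. On reaching an end it almost collides with the bound satellite and takes its place, and the released satellite becomes the new messenger.

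In the \emph{four-body model}, one binary is replaced by a single body of mass $1$, the \emph{mirror}, which reflects the messenger. Its coupling with a satellite is denoted by $k_*$, and its coupling with the center is arbitrary.

An $N$-body system \emph{contains} a model if it consists of that model, called the \emph{core}, and finitely many further bodies (possibly none), called \emph{spectators}. The masses and couplings of the spectators are arbitrary, provided that the satellites remain identical particles.

\subsection{The statements of the results}

\begin{Thm}\label{Thm5}
For each $0<\al<2$ there is $\mu_0>0$ such that the following holds. If $0<\mu<\mu_0$ and $0<|\kappa|<\mu_0$, then every system \eqref{EqN} containing the five-body model has
\begin{enumerate}
\item a noncollision singularity;
\item a super-hyperbolic orbit.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{Thm4}
For each $0<\al<2$ there is $\mu_0>0$ such that the following holds. Let $0<\mu<\mu_0$ and $0<|\kappa|<\mu_0$. Assume that $k_*<0$, or that $k_*>0$ and $\al>1$. Then every system \eqref{EqN} containing the four-body model has
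\begin{enumerate}
\item a noncollision singularity;
\item a super-hyperbolic orbit, if $\al\neq1$.
\end{enumerate}
\end{Thm}

Gravitation corresponds to $\kappa=k_*=\mu$. Nuclei of charge $Z$ and electrons of charge $-1$ correspond, after a change of units, to $\kappa=-(1-\mu)/Z$. Together with \eqref{EqLJ}, this gives the following.

\begin{Cor}
\begin{enumerate}
\item Let $N\geq5$ and $\al>0$. The gravitational problem has noncollision singularities for some masses if and only if $\al<2$. The same holds for super-hyperbolic orbits. For $1<\al<2$, both also exist when $N=4$.
\item A Coulomb system of two identical nuclei of sufficiently large mass and charge, and any number $n\geq3$ of electrons, has both kinds of solutions.
\item For every $0<\al<2$, there is an electrostatic four-body system with a noncollision singularity.
\end{enumerate}
\end{Cor}

The number four cannot be lowered, since Painlev\'e's theorem on three bodies extends to these potentials \cite[Section 2.4]{Q}. We claim no novelty for Newtonian gravity.

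\subsection{Backgrounds and implications}
The guiding idea comes from \cite{HX}. A messenger draws energy from a binary, the system is renormalized after each visit, and the return time is tuned so that the same mechanism takes either finite or infinite total time. In \cite{HX} the acceleration comes from a near triple collision, and the tuning parameter is a mass ratio.

Here we tune the acceleration itself. Heuristically, suppose that speeds are multiplied by $1+c\sqrt\mu$ at each visit. The accumulated recoil of the ends then multiplies their distance by about $1+2\sqrt\mu/c$. The return time is multiplied by about $1+(2/c-c)\sqrt\mu$, and this can be placed on either side of $1$.

We need a different accelerator because \cite{MM,Xi,GHX,HX} start from solutions with regularized double collisions, and such a regularization is unavailable for general $\al$. We use an almost elastic collision of two light bodies near a heavy one. This device is due to Gerver \cite{G2} and underlies \cite{DX,Xu}. It belongs to the theory of Poincar\'e's second species solutions \cite{BN}. The arrangement of two binaries and a messenger is that of \cite{Xi}, and our limiting motion resembles the point billiards of \cite{FKM}.

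There are two new ingredients. The first is a family of explicit collision cycles covering all $\al$. For $\al\neq1$ these are controlled through the precession of the binary, which is nontrivial for the reason behind Bertrand's theorem. The second is a gluing argument that needs only $C^0$ estimates of the true orbits. We start each piece of orbit \emph{at} the near collision, follow it in both time directions, and match consecutive pieces in mid-flight by a fixed point theorem.

Our results leave one range open. An attracting body deflects a passing particle by less than $\pi\al/(2-\al)$, so it cannot act as a mirror when $\al<1$.

\medskip
\noindent{\bf Problem.} \emph{Does the gravitational four-body problem have noncollision singularities for $0<\al<1$?}
\medskip

Section \ref{SPre} introduces coordinates and collision cycles. Section \ref{SMain} proves the theorems, assuming four propositions. Of these, Section \ref{STime} proves the two concerning the limiting motion, Section \ref{SPiece} the one concerning true orbits, and Section \ref{SCycle} the existence of cycles. Appendix \ref{App} contains a computation for the central force problem.

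\section{Preliminaries}\label{SPre}

From now on $0<\al<2$ is fixed, and $\Theta=2\pi/(2-\al)$.

\subsection{The central force problem}
The \emph{renormalization} $\cR_\Lambda$ divides velocities by $\Lambda$, multiplies lengths by $\Lambda^{2/\al}$, and multiplies times by $\Lambda^{1+2/\al}$. It preserves \eqref{EqN}.

Consider a noncircular orbit of $\ddot x=kf(x)$ with nonzero angular momentum. Let $r$ and $v$ be its radius and speed at pericenter, and put $\nu=2k/(\al r^\al v^2)$. The energy is positive exactly when $\nu<1$. Let $\Phi(\nu)$ be the polar angle swept by the whole orbit if $\nu\leq1$, and in one radial period if $1<\nu<2/\al$. The following classical facts are verified in Appendix \ref{App}.

\begin{Lm}\label{LmAngle}
\begin{enumerate}
\item $\Phi$ is continuous, and it increases strictly on $(-\infty,1]$, with $\Phi(-\infty)=0$, $\Phi(0)=\pi$ and $\Phi(1)=\Theta$. If $\al\neq1$, then $\Phi'$ has only isolated zeros in $(1,2/\al)$.
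\item Let $w^-\neq w^+$ be vectors of equal length, making an angle $\vartheta\in(0,\pi]$. Assume that $k<0$, or that $k>0$ and $\vartheta<\Theta-\pi$. Then there is a collision-free solution with $\dot x(\pm\infty)=w^\pm$ and pericenter at time $0$. Locally it can be chosen to depend continuously on $w^\pm$.
\end{enumerate}
\end{Lm}

\subsection{The coordinates of a binary}
In an isolated binary, the position $x$ of the satellite relative to the center solves $\ddot x=f(x)$. Put
$$E=\tfrac12|\dot x|^2-\tfrac1\al|x|^{-\al},\qquad G=\im(\bar x\dot x).$$
The internal energy of the binary is $\mu(1-\mu)E$. We call $(x,\dot x)$ \emph{regular} if $E<0$, $G\neq0$ and the orbit is not circular. On regular states we use coordinates $(I,\varphi,S)$ in which
$$\dot I=0,\qquad \dot\varphi=\Omega(I),\qquad \dot S=0.$$
Here $I\in\mathbb R^d$ and $\varphi\in(\mathbb R/2\pi\Z)^d$, and $\varphi$ and $S$ are invariant under $\cR_\Lambda$.

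If $\al\neq1$, we take $d=2$ and $I=(E,G)$, the angles are the mean anomaly and the mean longitude, and there is no variable $S$. Then $\Omega_2/\Omega_1=\pm\Phi(\nu)/2\pi$.

If $\al=1$, we take $d=1$ and $I=E$, and $\varphi$ is the mean anomaly. To define the \emph{shape} $S$, use the Levi-Civita variables $x=2z^2$, $P=\bar z\dot x$, $dt=4|z|^2ds$. They satisfy
\begin{equation}\label{EqLC}
z'=P,\qquad P'=2Ez,\qquad |P|^2-2E|z|^2=1.
\end{equation}
For $E=-\omega^2/2$ with $\omega>0$, set
\begin{equation}\label{EqShape}
\zeta_1=\omega\re z+i\re P,\qquad \zeta_2=\omega\im z+i\im P,\qquad S=e^{-i\pi/4}\zeta_1\bar\zeta_2/|\zeta_2|.
\end{equation}
We have $|\zeta_1|^2+|\zeta_2|^2=1$, the flow multiplies $(\zeta_1,\zeta_2)$ by $e^{-i\omega s}$, and $\zeta_2\neq0$ when $G\neq0$. So $S$ is a coordinate on the set of regular orbits of a given energy.

In both cases,
\begin{equation}\label{EqHom}
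\Omega(I)\text{ is proportional to }|E|^{\frac12+\frac1\al}\text{ along each orbit of the group }\cR_\Lambda.
\end{equation}
Hence $D\Omega$ is invertible if $\al=1$, or if $\al\neq1$ and $\Phi'(\nu)\neq0$. For the binary at the right end, we read these coordinates after a rotation by $\pi$.

\subsection{Exchanges and cycles}
In the limit $\mu,\kappa\to0$, two satellites near a center follow $\ddot x=f(x)$ independently, except when they collide. An \emph{exchange} is a tuple $\be=(x,v_b^-,v_m^-,v_b^+,v_m^+)$ with $x\neq0$ and
$$v_b^-+v_m^-=v_b^++v_m^+,\qquad |a^-|=|a^+|\neq0,\quad\text{where }a^\pm=v_m^\pm-v_b^\pm.$$
Here $x$ is the collision point, and $-$ and $+$ mean before and after. The subscripts $b$ and $m$ denote the bound satellite and the messenger; the two particles trade these roles. Exchanges form a manifold of dimension $7$.

We write $E^\pm,G^\pm,I^\pm,S^\pm$ for the quantities attached to $(x,v_b^\pm)$. We write $w^\pm$ for the velocity at $t=\pm\infty$ of the orbit of $(x,v_m^\pm)$. Conservation of energy reads $E^++\frac12|w^+|^2=E^-+\frac12|w^-|^2$.

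\begin{Def}\label{DefAdm}
An exchange is \emph{admissible} if
\begin{enumerate}
\item[(a)] $(x,v_b^\pm)$ are regular, and $(x,v_m^\pm)$ have positive energy and nonzero angular momentum;
\item[(b)] the two satellites with data $(x,v_b^\pm)$ and $(x,v_m^\pm)$ at time $0$ do not meet for $\pm t>0$;
\item[(c)] the angle between $a^-$ and $-a^+$ is positive and less than $\Theta-\pi$;
\item[(d)] local coordinates near $\be$ are given by $(I^-,w^-,G^+,w^+)$ if $\al\neq1$, and by $(E^-,S^-,w^-,w^+)$ if $\al=1$.
\end{enumerate}
\end{Def}

Admissibility is an open condition. For (b), this follows because $a^\pm\neq0$ and the messenger escapes.

We number the visits of the messenger, called \emph{events}, by $n\in\Z$. At event $n$ the left end is \emph{active} if $n$ is even, and the right end if $n$ is odd. The other end is \emph{passive}. In the four-body model the mirror is the right end.

\begin{Def}\label{DefCycle}
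A \emph{cycle} consists of speeds $u_n>0$, and of an admissible exchange $\be_n$ for each event at a binary, all periodic in $n$ with an even period $p$, such that:
\begin{enumerate}
\item $w^-(\be_n)=(-1)^{n-1}u_{n-1}$ and $w^+(\be_n)=(-1)^nu_n$. At the mirror, $u_n=u_{n-1}$.
\item $(I^+,S^+)(\be_n)=(I^-,S^-)(\be_{n+2})$, and $D\Omega$ is invertible at $I_n:=I^+(\be_n)$.
\item Put $E_n=E^+(\be_n)$, with $E_n=0$ at the mirror. The number $\gamma=-E_n-E_{n-1}-u_n^2/2$, which is independent of $n$ by conservation of energy, satisfies $0<\gamma<\min_nu_n^2/\al$.
\item If $\al=1$, consider the maps $S^-\mapsto S^+$ with $E^-,w^\pm$ frozen at their values for $\be_n$. For each binary, the derivative of their composition over one period has no eigenvalue of modulus $1$.
\end{enumerate}
Let $\langle\cdot\rangle$ denote the average over a period. The cycle is \emph{fast} if $2\gamma\langle1/u\rangle<\langle u\rangle$, and \emph{slow} if $2\gamma\langle1/u\rangle>\langle u\rangle$.
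\end{Def}

The number $\mu\gamma$ will be the recoil energy of the ends, to leading order.

\begin{Prop}\label{PropCycle}
The five-body model has a fast cycle and a slow cycle. The four-body model has a fast cycle, and it has a slow cycle if $\al\neq1$.
\end{Prop}

The proof is in Section \ref{SCycle}.

\section{The gluing scheme and proof of Theorems \ref{Thm5} and \ref{Thm4}}\label{SMain}

Fix a fast or slow cycle. Positions and velocities are taken relative to the mass center of the core. The two ends, of mass $1$, and the messenger, of mass $\mu$, are called the \emph{clusters}.

\subsection{The skeleton}
We first treat the clusters as points that interact only when they meet.

\begin{Prop}\label{PropSkel}
For small $\mu>0$ there are numbers $\lambda,\sigma>1$, both $1+O(\sqrt\mu)$, and for each $\chi>0$ a motion of the clusters on the real axis, called the \emph{skeleton}, with the following properties. Put $\tau=\sigma/\lambda$.
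\begin{enumerate}
\item The mass center stays at $0$. The motion is uniform between times $t_n$, $n\in\Z$. At $t_n$ the messenger meets the active end, and the passive end keeps its velocity.
\item Assign the value $\cR_{\lambda^n}^{-1}I_n$ of $I$, during $(t_n,t_{n+2})$, to the binary active at $t_n$. Then the kinetic energies of the clusters and the internal energies of the binaries add up to zero.
\item The positions at $t_n$ divided by $\chi\sigma^n$, the velocities on $(t_n,t_{n+1})$ divided by $\lambda^n$, and $(t_{n+1}-t_n)/(\chi\tau^n)$ are $p$-periodic and independent of $\chi$. Up to $O(\sqrt\mu)$, they describe ends at rest at $\pm\frac12$ and a messenger with velocity $(-1)^nu_n$.
\item $\tau<1$ if the cycle is fast, and $\tau>1$ if it is slow.
\end{enumerate}
\end{Prop}

This is proved in Section \ref{STime}. Put
$$s_n=\tfrac12(t_n+t_{n+1}),\qquad J_n=[s_{n-1},s_n],\qquad t_\infty=\lim_{n\to\infty}t_n,\qquad \chi_n=\chi\sigma^n\lambda^{2n/\al},$$
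and choose the origin of time so that $s_{-1}=0$. After applying $\cR_{\lambda^n}$, the length of $J_n$ and the distance between the ends are both comparable to $\chi_n$. For each binary of the skeleton, fix a continuous $\mathbb R^d$-valued function $\bar\varphi(t)$ with derivative $\Omega(I)$.

\subsection{The model pieces and the key linear estimate}
A \emph{state} lists the positions and velocities of the clusters (eight free real numbers) and the pair $(I,\varphi)$ of each binary, with $\varphi$ lifted to $\mathbb R^d$. Shapes are treated separately.

A \emph{model piece} on $J_n$ is a path of states in which the clusters move uniformly, $\dot I=0$ and $\dot\varphi=\Omega(I)$, except at one time $t_n^*$. At that time the messenger meets the active end. Their velocities and the active $I$ may jump, subject to conservation of momentum and energy. The angles are continuous, and we require that
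\begin{equation}\label{EqPin}
\varphi(t_n^*)=\bar\varphi(t_n)\quad\text{for the active binary}.
\end{equation}

Model pieces near the skeleton are parametrized by $Y=(Y^{\rm out},Y^{\rm in})$. The part $Y^{\rm out}$ consists of $t_n^*$ and of the position, velocity and $(I,\varphi)$ of the passive end at that time. Let $w^\pm$ be the velocity of the messenger relative to the active end. Then
$$Y^{\rm in}=\begin{cases}(I^-,w^-,G^+,w^+)&\text{at a binary, }\al\neq1,\\ (E^-,w^-,w^+)&\text{at a binary, }\al=1,\\ (w^-,\arg w^+)&\text{at the mirror.}\end{cases}$$
In every case $Y$ has the same dimension as a state, namely $8+4d$ for five bodies and $8+2d$ for four.

On $J_n$ we \emph{normalize} states and parameters as follows. We subtract their skeleton values, apply $\cR_{\lambda^n}$, and then divide times, cluster positions and angles $\varphi$ by $\chi_n$. Let $M_n(Y_n,Y_{n+1})$ be the difference at $s_n$ between the states of two consecutive model pieces, in the units of $J_n$. By Proposition \ref{PropSkel}, the map $M_n$ is smooth, $p$-periodic in $n$ and independent of $\chi$, and $M_n(0,0)=0$.

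Write $M(Y)=(M_n(Y_n,Y_{n+1}))_n$, and let $\cL$ be the linearization of $M$ at $0$. Let $\ell_\rho$ be the space of sequences $(Y_n)_{n\geq0}$ with finite norm $\sup\rho^{-n}|Y_n|$. We call a right inverse of an operator on $\ell_\rho$ \emph{good} if it is linear, bounded, and continuous for termwise convergence on bounded sets.

For $\al=1$, let $\Sigma$ be the list of the shapes of all binaries before event $n$, minus their values in the cycle. By Definition \ref{DefAdm}(d), the renormalized data in $Y^{\rm in}$ and the active shape determine an exchange near $\be_n$. Let $F_n(\Sigma,Y)$ be the corresponding list after this exchange. A passive shape is left unchanged. Then
\begin{equation}\label{EqF}
F_n(\Sigma,Y)=A_n\Sigma+O(|\Sigma|^2+|Y|+\sqrt\mu),
\end{equation}
where the $p$-periodic matrices $A_n$ and the implied constant depend only on the cycle. Put $(\cL_S\Sigma)_n=\Sigma_{n+1}-A_n\Sigma_n$. When $\al\neq1$, everything concerning $\Sigma$ is to be omitted.

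\begin{Prop}\label{PropLin}
For each sufficiently small $\mu>0$, the operator $\cL$ has a good right inverse $\cK$ on $\ell_\rho$ for all but finitely many $\rho>0$. The operator $\cL_S$ has a good right inverse $\cK_S$ on the space of bounded sequences.
\end{Prop}

This is also proved in Section \ref{STime}. Fix $\beta$ with $\al/2<\beta<\min(1,\al)$. Since $\tau\neq1$, we can choose a value of $\rho$ allowed by the proposition such that
\begin{equation}\label{EqRho}
\max\big\{\lambda^{-2\beta/\al},\ \lambda^{-1}\min(\tau,\tau^{-\al})\big\}<\rho<\lambda^{-1}.
\end{equation}
Set $\eps_n=\chi^{-\beta}\rho^n$. Then $\chi_n^{-\beta}\leq\eps_n$ for $n\geq0$.

\subsection{The true pieces}
In every force that involves a spectator, we temporarily replace $f(x)$ by
\begin{equation}\label{EqCut}
-x/\max(|x|,\chi+t)^{\al+2}.
\end{equation}
Let $\mathcal X$ be the set of spectator paths $X=(X_1,X_2,\dots)$ on $[0,t_\infty)$ such that $X_j(t)-2ij(\chi+t)$ vanishes at $t=0$ and is $\frac1{10}$-Lipschitz. This set is convex, and it is compact for locally uniform convergence. Given $X\in\mathcal X$, the core obeys its own equations with additional accelerations $O((\chi+t)^{-1-\al})$. These include the inertial term that keeps its mass center at $0$.

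The \emph{true piece} with parameters $(Y,\Sigma,X)$ is the solution of these equations with the following data at the time $t_n^*$, described after applying $\cR_{\lambda^n}$. The passive end has the data listed in $Y^{\rm out}$ and $\Sigma$. This also fixes the position and velocity of the mass center of the remaining bodies of the core.

At the mirror, the relative motion is put at the pericenter of the two-body orbit with asymptotic velocities $w^\pm$. This orbit is provided by Lemma \ref{LmAngle}(2), and this is where the hypothesis on $k_*$ is used.

At a binary, let $\be$ be the exchange near $\be_n$ determined by $Y^{\rm in}$ and $\Sigma$. By Definition \ref{DefAdm}(c) and Lemma \ref{LmAngle}(2), there is a solution of
$$\Gamma''=2\operatorname{sgn}(\kappa)f(\Gamma),\qquad \Gamma'(-\infty)=a^-,\qquad \Gamma'(+\infty)=-a^+,$$
with pericenter at $0$, depending continuously on $\be$. The positions $x_1,x_2$ of the two satellites relative to the center are given the data
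\begin{equation}\label{EqData}
x_1+x_2=2x,\quad \dot x_1+\dot x_2=v_b^-+v_m^-,\quad x_1-x_2=|\kappa|^{1/\al}\Gamma(0),\quad \dot x_1-\dot x_2=\Gamma'(0).
\end{equation}

\begin{Prop}\label{PropPiece}
There is $r_0>0$ such that for each $\dt\in(0,r_0)$ there is $\mu_0>0$ with the following property. Fix $0<\mu,|\kappa|<\mu_0$ and the other masses and couplings. Then there is $C$ such that for all large $\chi$, all $n\geq0$, $|Y|,|\Sigma|\leq r_0$ and $X\in\mathcal X$, the true piece exists and is collision-free on $J_n$. Moreover, there is a parameter $\hat Y$ such that:
\begin{enumerate}
\item $|\hat Y-Y|\leq\dt$.
\item At both endpoints of $J_n$ the binaries are regular. For suitable lifts of the angles, the normalized states there differ by at most $C\eps_n$ from those of the model piece $\hat Y$.
\item Throughout $J_n$, each body of the core is within normalized distance $C\eps_n$ of its cluster in that model piece.
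\item The lists of shapes at the two endpoints differ by at most $\dt$ from $\Sigma$ and $F_n(\Sigma,Y)$ respectively.
\end{enumerate}
The piece, $\hat Y$ and the lifted angles depend continuously on $(Y,\Sigma,X)$. The number $r_0$ depends only on the cycle, and $\mu_0$ only on the cycle and $\dt$.
\end{Prop}

The proof is in Section \ref{SPiece}. The error in (1) comes from $\mu$ and $\kappa$ and does not decay with $n$. It will be absorbed by a change of $Y$, so that only the decaying error in (2) is passed to $\cK$.

\subsection{Proof of Theorems \ref{Thm5} and \ref{Thm4}}
By Proposition \ref{PropCycle}, it is enough to show that a fast cycle gives a noncollision singularity and a slow cycle gives a super-hyperbolic orbit.

\medskip
{\bf Step 1.} {\it The mismatches.}

Let $r<\min(r_0,\frac13)$ be a small positive number and put $\dt=r^2$. Take $\mu_0\leq\dt^2$ small enough for Propositions \ref{PropSkel}, \ref{PropLin} and \ref{PropPiece}. For a constant $K$ to be chosen, let $\mathcal B$ be the set of $(Y,W,\Sigma,X)$ with
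$$|Y_n|\leq2\dt,\qquad |W_n|\leq K\eps_n,\qquad |\Sigma_n|\leq r\quad(n\geq0),\qquad X\in\mathcal X,$$
where $W_n$ lies in the same space as $Y_n$. In the product topology, $\mathcal B$ is a compact convex subset of a locally convex space.

A point of $\mathcal B$ defines a true piece $(Y_n,\Sigma_n,X)$ on each $J_n$. By Proposition \ref{PropPiece}(2), the mismatch between the states of consecutive pieces at $s_n$ is
\begin{equation}\label{EqMis}
M_n(\hat Y_n,\hat Y_{n+1})+\mathcal E_n,\qquad |\mathcal E_n|\leq C_1\eps_n,
\end{equation}
where $C_1$ is independent of $\chi$ and $K$. Let $N_n$ be the list of shapes of piece $n+1$ at $s_n$, minus that of piece $n$. By Proposition \ref{PropPiece}(4) and \eqref{EqF},
$$|N_n-(\cL_S\Sigma)_n|\leq C_0r^2,$$
where $C_0$ depends only on the cycle.

We choose the constants in the following order. First we take $r$ with $\|\cK_S\|C_0r\leq1$. This fixes $\mu_0$. We then fix the masses, the couplings and $\rho$, and put $K=\|\cK\|(C_1+1)$. Finally we take $\chi$ large.

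\medskip
{\bf Step 2.} {\it The fixed point.}

Define a map on $\mathcal B$ by
$$Y'=W+Y-\hat Y,\qquad W'=\cK\big(\cL W-M(W)-\mathcal E\big),\qquad \Sigma'=\cK_S(\cL_S\Sigma-N).$$
To define $X'$, evaluate the modified accelerations of the spectators along $X$ and the true pieces. Then integrate twice, with initial positions $2ij\chi$ and initial velocities $2ij$. The resulting map is continuous.

For large $\chi$ it sends $\mathcal B$ into itself. Indeed, $|Y_n'|\leq K\eps_n+\dt\leq2\dt$. The $n$-th term of $\cL W-M(W)$ is $O(K^2\eps_n^2)$, hence at most $\eps_n$, and so $|W_n'|\leq K\eps_n$. The choice of $r$ gives $|\Sigma_n'|\leq r$. The velocity of each spectator changes by at most a constant times $\int_0^\infty(\chi+t)^{-1-\al}dt=O(\chi^{-\al})$, so $X'\in\mathcal X$.

By the Schauder--Tychonoff theorem the map has a fixed point. At this point $\hat Y=W$. Applying $\cL$ and $\cL_S$ to the next two equations gives $M(W)+\mathcal E=0$ and $N=0$. By \eqref{EqMis}, consecutive pieces have the same states and shapes at each $s_n$. After relabeling the identical satellites, the pieces and $X$ form one solution of the modified equations on $[0,t_\infty)$, with no collision in the core.

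\medskip
{\bf Step 3.} {\it Removing the modification.}

The skeleton lies on the real axis, and $|\hat Y_n|\leq K\eps_n$. By Proposition \ref{PropPiece}(3), the distance from any body of the core to the real axis during $J_n$ is
$$O(\eps_n\chi\sigma^n)=O\big(\chi^{-\beta}(\rho\lambda)^n\chi\tau^n\big)=O\big(\chi^{-\beta}(\chi+t)\big).$$
Here we used $\rho\lambda<1$ and the bound $\chi\tau^n=O(\chi+t)$ on $J_n$. By the definition of $\mathcal X$, each spectator is therefore at distance more than $\chi+t$ from every other body. So \eqref{EqCut} agrees with $f$ along the solution. Restoring the motion of the mass center of the core, we obtain a collision-free solution of \eqref{EqN}.

\medskip
{\bf Step 4.} {\it The total time.}

On $J_n$ the distance between the ends is comparable to $\chi\sigma^n$, which tends to infinity. The length of $J_n$ is comparable to $\chi\tau^n$. For a fast cycle $\tau<1$, so $t_\infty<\infty$ and the solution is a noncollision singularity. For a slow cycle $\tau>1$, so $t_\infty=\infty$ and $t=O(\chi\tau^n)$ on $J_n$. Then $\operatorname{diam}Q(t)/t$ is at least a positive constant times $\lambda^n$, and the solution is super-hyperbolic. \qed

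\section{The return time and its variation}\label{STime}

\subsection{Proof of Proposition \ref{PropSkel}}
Put $c=\langle u\rangle/\sqrt\gamma$ and $\lambda=1+c\sqrt\mu$. We look for speeds $U_n=\lambda^n\hat u_n$ with $\hat u$ of period $p$, and we set
$$V_n=\mu\sum_{j\leq n}U_j=\sqrt\mu\,\lambda^n\hat v_n,\qquad \hat v_n=\frac{\sqrt\mu}{1-\lambda^{-p}}\sum_{j=0}^{p-1}\lambda^{-j}\hat u_{n-j}.$$
On $(t_n,t_{n+1})$, give the messenger the velocity $(-1)^nU_n$, the end it has left the velocity $-(-1)^nV_n$, and the other end the velocity $(-1)^nV_{n-1}$. The total momentum is zero, and passive ends keep their velocities. Property (2) becomes
\begin{equation}\label{EqSkel}
\hat u_n^2+\hat v_n^2+\lambda^{-2}\hat v_{n-1}^2+2(1-\mu)(E_n+\lambda^{-2}E_{n-1})=0.
\end{equation}

The quantity $\hat v_n$ is smooth in $(\sqrt\mu,\hat u)$ and equals $\langle\hat u\rangle/c$ at $\mu=0$. So at $\mu=0$, equation \eqref{EqSkel} reads $\hat u_n^2+2\langle\hat u\rangle^2/c^2=u_n^2+2\gamma$, which is solved by $\hat u=u$. The Jacobian matrix there is a positive diagonal matrix plus a positive multiple of the matrix of ones, so it is invertible. The implicit function theorem gives a solution with
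$$\hat u_n=u_n+O(\sqrt\mu),\qquad \hat v_n=\sqrt\gamma+O(\sqrt\mu).$$

Let $D_n$ be the distance between the ends at $t_n$. Take $D_0=\chi$ and put the mass center at $0$. The meeting conditions are
$$D_n=(U_n-V_{n-1})(t_{n+1}-t_n),\qquad D_{n+1}=(U_n+V_n)(t_{n+1}-t_n).$$
They determine the motion up to a time translation. The ratio $D_{n+1}/D_n$ is $p$-periodic and equals $1+2\sqrt{\mu\gamma}/u_n+O(\mu)$. Let $\sigma$ be its geometric mean over a period. Then (3) holds, and
$$\log\tau=\sqrt{\mu/\gamma}\,\big(2\gamma\langle1/u\rangle-\langle u\rangle\big)+O(\mu),$$
which gives (4). \qed

\subsection{Proof of Proposition \ref{PropLin}}

{\bf Step 1.} {\it The equation $\cL Y=0$ on $\Z$ has no nonzero solution of finite support.}

Such a solution is an infinitesimal variation of the skeleton through model pieces that match to first order. In this step $\dt$ denotes the variation. Let $n$ be the first index with $\dt Y_n\neq0$. The state at $s_{n-1}$ is unvaried, and so are $t_n^*$, the passive data, $I^-$ and $w^-$. We get a contradiction by showing that $\dt w^+$ and $\dt I^+$ vanish as well.

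If the active end is a binary, condition \eqref{EqPin} at the events $n$ and $n+2$ gives
$$D\Omega\,\dt I^+=-\Omega\,\frac{\dt t^*_{n+2}}{t_{n+2}-t_n}.$$
Since $D\Omega$ is invertible, \eqref{EqHom} shows that $\dt I^+$ is tangent to the orbit of $\cR_\Lambda$ and that
\begin{equation}\label{EqVar}
\Big(\frac12+\frac1\al\Big)\frac{\dt E^+}{E^+}=-\frac{\dt t^*_{n+2}}{t_{n+2}-t_n}.
\end{equation}
In particular $\dt E^+=0$ implies $\dt I^+=0$. By conservation of energy, it is therefore enough in all cases to prove that $\dt w^+=0$.

Suppose first that the passive end is a binary. Its path and its angles are unvaried up to event $n+1$, so \eqref{EqPin} gives $\dt t^*_{n+1}=0$. The messenger thus travels between two unvaried points of space-time. Its velocity is unvaried, and conservation of momentum gives $\dt w^+=0$.

Suppose next that the passive end is the mirror. Its path up to event $n+1$ is unvaried and lies on the real axis, so $\dt w^+$ is real. Let $\dt U$ be the variation of the speed $U_n$. In the limit $\mu\to0$ the ends are at rest, and the round trip takes the time $2D_n/U_n$. Hence
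$$-\frac{\dt t^*_{n+2}}{t_{n+2}-t_n}=(1+o(1))\frac{\dt U}{U_n},\qquad \frac{\dt E^+}{E^+}=\Big(\frac{u_n^2}{u_n^2/2+\gamma}+o(1)\Big)\frac{\dt U}{U_n}.$$
The second formula is conservation of energy, with $-E_n=u_n^2/2+\gamma$. Now \eqref{EqVar} becomes $(u_n^2/\al-\gamma+o(1))\dt U=0$. By Definition \ref{DefCycle}(3) we get $\dt U=0$ for small $\mu$, and so $\dt w^+=0$.

\medskip
{\bf Step 2.} {\it The right inverses.}

Group the indices into blocks of length $p$. Then $(\cL Y)_j=\mathbf AY_j+\mathbf BY_{j+1}$ with constant square matrices $\mathbf A,\mathbf B$. Suppose that $\det(\mathbf A+z\mathbf B)$ vanished identically. Then there would be a nonzero polynomial vector $\sum P_jz^j$ annihilated by $\mathbf A+z\mathbf B$, and $Y_j=P_{-j}$ would contradict Step 1.

So for all but finitely many $\rho$, the determinant has no zero on $|z|=\rho^p$. On this circle $(\mathbf A+z\mathbf B)^{-1}=\sum_{l\in\Z}C_lz^l$, with real $C_l$ and $\sum|C_l|\rho^{pl}<\infty$. Extend $g\in\ell_\rho$ by zero to negative indices and put $(\cK g)_j=\sum_lC_lg_{j+l}$. This is a bounded right inverse, and it is good by dominated convergence.

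For $\cL_S$, the determinant vanishes at a point of the unit circle only if that point is an eigenvalue of $A_{p-1}\cdots A_0$. Definition \ref{DefCycle}(4) excludes this, so the same construction works with $\rho=1$. \qed

\section{The near collision and proof of Proposition \ref{PropPiece}}\label{SPiece}

We apply $\cR_{\lambda^n}$ and measure time from $t_n^*$. We treat positive times; negative times are handled in the same way.

Choose $r_0$ so that the following holds for small $\mu$ and $|Y|,|\Sigma|\leq2r_0$. The exchanges $\be$ lie in a fixed compact set of admissible exchanges, and the passive binary lies in a fixed compact set of regular states. In the model piece, $t_n^*$ is at distance comparable to $\chi_n$ from both endpoints of $J_n$, and the passive end stays at distance at least $\chi_n/4$ from the other clusters. This is possible by Proposition \ref{PropSkel}(3).

\medskip
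{\bf Step 1.} {\it The remote forces.}

Call an acceleration \emph{remote} if it is due to the spectators, or to a force between the passive end and the rest of the core. We work under the bootstrap assumption that these two parts of the core stay at distance at least $\chi_n/10$. Their interaction then contributes $O(\chi_n^{-\al})$ to the time integral of the absolute values of the accelerations. In the original units, the spectators contribute a constant times
$$\int_{J_n}(\chi+t)^{-1-\al}dt=O\big(\chi^{-\al}\min(\tau,\tau^{-\al})^n\big),$$
and renormalization divides this by $\lambda^n$. By \eqref{EqRho},
\begin{equation}\label{EqRemote}
\int_{J_n}|\text{remote accelerations}|\,dt\leq C\eps_n.
\end{equation}
Here and below $C$ may depend on the masses, the couplings and $\dt$, but not on $n$, $\chi$ or the parameters of the piece. Since $\chi$ is chosen last, the right side of \eqref{EqRemote} is as small as we wish.

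\medskip
{\bf Step 2.} {\it Bounded times.}

At a binary, the equations of the two satellites are
$$\ddot x_j=f(x_j)+\mu f(x_{3-j})+\kappa f(x_j-x_{3-j})+\text{remote terms},\qquad j=1,2.$$
In this step $o(1)$ refers to the limit in which $\mu$, $\kappa$ and the integral \eqref{EqRemote} tend to zero, uniformly in $\be$. Fix $T_0>0$. We claim that there is no collision on $[0,T_0]$, that the velocities stay bounded there, and that at time $T_0$ the satellites $x_1,x_2$ are $o(1)$-close, with their velocities, to the orbits of $(x,v_b^+)$ and $(x,v_m^+)$ respectively.

Put $\Delta=x_1-x_2$ and $l=|\kappa|^{1/\al}$. While both satellites are near $x$, we have
$$\ddot x_1+\ddot x_2=O(1),\qquad \ddot\Delta=2\kappa f(\Delta)+O(1),$$
up to remote terms. By \eqref{EqData} and Gronwall's inequality, $\Delta(ls)/l=\Gamma(s)+o(1)$ in $C^1[0,L]$ for each fixed $L$. Also, as $L\to\infty$, we have $\Gamma'(L)=-a^++O(L^{-\al})$ and $\Gamma(L)/L\to-a^+$.

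As long as $|\Delta(t)|\geq|a^+|t/2$, the impulse of the mutual force after the time $Ll$ is at most a constant times
$$|\kappa|\int_{Ll}^\infty t^{-1-\al}dt=O(L^{-\al}).$$
Thus $\dot\Delta=-a^++O(L^{-\al}+t)+o(1)$. For large $L$, the lower bound on $|\Delta|$ therefore persists on $[Ll,t']$, where $t'>0$ is small and independent of $L$.

On this interval, each satellite starts within $O(L^{-\al})+o(1)$ of the claimed data, and it follows $\ddot x=f(x)$ up to an impulse of the same size. Since $L$ is arbitrary, the claim holds up to time $t'$. On $[t',T_0]$, the limiting orbits stay away from the center and from each other by Definition \ref{DefAdm}(a),(b). The claim follows by continuous dependence.

At the mirror, the relative motion differs from the prescribed two-body orbit only through the remote terms, so the analogous claim is immediate.

\medskip
{\bf Step 3.} {\it The long flight.}

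Let $y$ be the position of the messenger relative to the mass center of the active end, and let $x$ now be the relative position in the active binary. While this binary stays in a compact set of regular states and $|y|$ is large,
$$|\ddot y|+|\ddot x-f(x)|\leq C_2|y|^{-1-\al}+\text{remote terms}.$$
The same bound, up to a constant factor, holds for $|\dot I|$, $|\dot S|$ and $|\dot\varphi-\Omega(I)|$.

At a binary, $C_2$ is independent of $\mu$ and $\kappa$, and we choose $T_0$ before $\mu_0$. At the mirror, we choose $T_0$ after the masses and couplings. In both cases we take $T_0$ so large that $C_2T_0^{-\al}$ is much smaller than $\dt$, and so are $|\dot y(T_0)-w^+|$ and $|y(T_0)/T_0-w^+|$ on the limiting orbit.

Step 2 and a bootstrap on the inequality $|y|\geq|w^+|t/2$ now show that, up to the endpoint of $J_n$, both $\dot y$ and $y/t$ stay within a small fraction of $\dt$ of $w^+$. Likewise $(I,S)$ stays within a small fraction of $\dt$ of $(I^+,S^+)(\be)$. Let $\hat w^+$ and $\hat I^+$ be the values of $\dot y$ and $I$ at the endpoint. Then
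$$|\dot y(t)-\hat w^+|+|I(t)-\hat I^+|\leq C(t^{-\al}+\eps_n),\qquad t\geq T_0.$$
We integrate once more and use $\beta<\min(1,\al)$. This gives
\begin{equation}\label{EqFlight}
|y(t)-\hat w^+t|+|\varphi(t)-\varphi(T_0)-\Omega(\hat I^+)t|\leq C(\chi_n^{1-\beta}+\eps_n\chi_n)\leq2C\eps_n\chi_n.
\end{equation}

The passive end, and the mass center of the rest of the core, are perturbed only by remote terms. So their velocities and the passive $(I,S)$ change by $O(\eps_n)$. Their positions and the passive angles differ from the model values by $O(\eps_n\chi_n)$. For small $r_0$ and large $\chi$, these estimates strictly improve the distance assumption of Step 1. Hence the piece exists on all of $J_n$ and has no collision.

\medskip
{\bf Step 4.} {\it The parameter $\hat Y$.}

Let $\hat w^-$ and $\hat I^-$ be the values at the initial endpoint. Put $\hat Y^{\rm out}=Y^{\rm out}$, and read $\hat Y^{\rm in}$ from $\hat I^\pm$ and $\hat w^\pm$. Step 3 gives assertions (1) and (4).

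One endpoint quantity is not recorded in $\hat Y^{\rm in}$, namely $\hat E^+$ at a binary and $|\hat w^+|$ at the mirror. In the model piece it is determined by conservation of energy. In the true piece, the internal energy of the active end together with the messenger changes by $O(\eps_n)$, by \eqref{EqRemote} and the bound on the velocities. At the endpoints, the potential energy between them is $O(\chi_n^{-\al})$. So this quantity agrees with its model value up to $O(\eps_n)$.

It remains to choose the lifts. The passive angles have the lift prescribed by $Y^{\rm out}$. By Step 2, the active angles $\varphi(\pm T_0)$ are uniformly close to those of the limiting orbits, which are continuous functions on a compact convex set of parameters. So they have bounded continuous lifts. Adding an element of $2\pi\Z^d$ that is independent of $(Y,\Sigma,X)$, we arrange that $|\varphi(\pm T_0)-\bar\varphi(t_n)|\leq C$.

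Assertions (2) and (3) now follow from \eqref{EqFlight} and \eqref{EqPin} after division by $\chi_n$. Continuity follows from continuous dependence for collision-free solutions on the compact interval $J_n$. \qed

\section{The cycles and proof of Proposition \ref{PropCycle}}\label{SCycle}

We describe the exchanges at the left end. Those at the right end are obtained by a rotation by $\pi$.

\subsection{The case $\al\neq1$}

\begin{Lm}\label{LmSym}
Let $\al\neq1$ and $h>0$. For small $u>0$, there is an admissible exchange with $w^\pm=\pm u$, $I^+=I^-$ and $E^\pm=-hu^2$, such that $D\Omega(I^\pm)$ is invertible.
\end{Lm}

\begin{proof}
Consider the orbit of $\ddot x=f(x)$ with angular momentum $1$ and energy $u^2/2$ whose polar angle tends to $0$ as $t\to-\infty$. It sweeps an angle greater than $\pi$. Let $r$ and $R$ be its radius and radial velocity at the polar angle $\pi$.

By Lemma \ref{LmAngle}(1), these converge as $u\to0$ to their values on the orbit of zero energy. That orbit has its pericenter at the angle $\Theta/2\neq\pi$. So the limit of $R$ is positive if $\al<1$, and negative if $\al>1$.

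Take $x=-r$. Describe each velocity by its radial component and its angular momentum, and set
$$v_m^\mp=(\pm R,1),\qquad v_b^\mp=(\mp R,G_b),\qquad G_b=\sqrt{1-(1+2h)u^2r^2}.$$
This is an exchange with $E^\pm=-hu^2$ and $G^\pm=G_b$. The motion after it is the time-reversed reflection, in the real axis, of the motion before it. Hence $w^\pm=\pm u$.

Condition (a) holds for small $u$. In radial and transverse components, $a^-=(2R,q)$ and $-a^+=(2R,-q)$, where $q=(1-G_b)/r$ is small and positive. This gives (c).

\medskip
{\it Condition} (b). By symmetry we only consider $t>0$. At a common radius $\varrho$, the radial velocities of the two satellites satisfy
\begin{equation}\label{EqRadial}
\dot r_m^2-\dot r_b^2=(1+2h)u^2(1-r^2/\varrho^2),
\end{equation}
which is positive for $\varrho>r$. If $\al>1$, the messenger starts outwards and the bound satellite inwards. Then \eqref{EqRadial} gives $r_m>r_b$ for all $t>0$.

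Let $\al<1$, so that $\pi<\Theta<2\pi$. The messenger starts inwards and returns to the radius $r$ after a bounded time, during which the bound satellite moves outwards. After that, \eqref{EqRadial} allows at most one time $t_c$ at which $r_m=r_b$.

This time precedes the first apocenter of the bound satellite. Indeed, after applying $\cR_u$, the two radii converge as $u\to0$ to radial motions that leave the origin at time $0$ with energies $\frac12$ and $-h$. The first of these is ahead when the second reaches its apocenter. By Lemma \ref{LmAngle}(1), the polar angle of the bound satellite at $t_c$ therefore lies in $[\pi,\Theta+o(1)]$.

On the other hand, $t_c\to\infty$ as $u\to0$. For when $u=0$, the two radii are $\varrho_0(t-t')$ and $\varrho_0(t+t')$, where $t'>0$ and $\varrho_0$ is even and strictly increasing on $[0,\infty)$. These differ for all $t>0$. So the polar angle of the messenger at $t_c$ is $2\pi-o(1)$, and the satellites do not meet.

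\medskip
{\it Condition} (d). Take a tangent vector, denoted by $\dt$, that annihilates $(I^-,w^-,G^+,w^+)$. All four energies are then unvaried, and the angular momenta of the messenger before and after have a common variation $\dt G_m$.

Since $R\neq0$, each radial velocity is locally a function of the radius, energy and angular momentum. So the radial velocities after the exchange vary oppositely to the corresponding ones before it. Conservation of momentum gives $\dt(R_m^-+R_b^-)=0$, and hence $\dt\big((R_m^-)^2-(R_b^-)^2\big)=0$. By the energy relations, this says
\begin{equation}\label{EqdG}
\dt G_m=(1+2h)u^2r\,\dt r.
\end{equation}

Let $\vartheta$ be the polar angle of $x$. At the fixed energy, the asymptotic polar angles of the messenger are $\vartheta\pm\Psi(r,G_m)$, where $\Psi$ is the angle swept between the collision point and infinity. Both are unvaried, so $\dt\vartheta=\dt\Psi=0$.

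The quantity $|\partial_r\Psi|=1/(r^2|R|)$ is bounded away from $0$ as $u\to0$, while $\partial_G\Psi$ stays bounded. To see the latter, split $\Psi$ into the angle swept on a compact arc and the tail
$$\int_{r_1}^\infty G\varrho^{-2}\Big(u^2+\tfrac2\al\varrho^{-\al}-G^2\varrho^{-2}\Big)^{-1/2}d\varrho,$$
with $r_1$ large. The $G$-derivative of the integrand is $O(\varrho^{\al/2-2})$, uniformly in $u$. For small $u$, the equations $\dt\Psi=0$ and \eqref{EqdG} thus force $\dt r=\dt G_m=0$. So the tangent vector is zero, which proves (d).

Finally, by (d) and openness, we may change the common value $G^-=G^+$ slightly while keeping $E^-$ and $w^\pm$ fixed. By Lemma \ref{LmAngle}(1), we can make $D\Omega$ invertible in this way.
\end{proof}

Use this exchange at every event at a binary, with $u_n=u$ and $p=2$. Then $\gamma/u^2$ equals $2h-\frac12$ in the five-body model and $h-\frac12$ in the four-body model, so it can be given any positive value. A value in $(0,\frac12)$ gives a fast cycle, and a value in $(\frac12,\frac1\al)$ gives a slow cycle.

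\subsection{The case $\al=1$}
Here the binary does not precess. We construct a hyperbolic periodic sequence of shapes by slightly modulating its energy.

\medskip
{\bf Step 1.} {\it Exchanges in Levi-Civita variables.}

Let the collision point be $z=z_1+iz_2$ with $z_2>0$, and let $w^\pm=\pm u^\pm$ with $u^\pm>0$. By \eqref{EqLC}, the messenger has these asymptotic velocities when it has energy $(u^\pm)^2/2$ and $z\pm P_m^\pm/u^\pm$ is real. We take the branch
\begin{equation}\label{EqPm}
P_m^\pm=\sqrt{1+(u^\pm z_1)^2}\mp iu^\pm z_2.
\end{equation}
Put $\Delta=P_m^+-P_m^-=P_b^--P_b^+$. Conservation of energy says that $\Delta$ is orthogonal to $P_m^+-P_b^-$. Since $\im\Delta=-(u^++u^-)z_2\neq0$, this gives
\begin{equation}\label{EqPb}
\im P_b^-=-(u^++\theta)z_2,\qquad \im P_b^+=(u^--\theta)z_2,
\end{equation}
where $\theta$ is a smooth multiple of $\re\Delta$.

Write $E^\pm=-(\omega^\pm)^2/2$. When $u^\pm=\omega^\pm=1$, we have $\re\Delta=\theta=0$. For each small shape $S^-=\xi_1+i\xi_2$ we then obtain the exchange
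\begin{equation}\label{EqBase}
z=\xi_1+ib,\quad P_b^\pm=\xi_2\pm ib,\quad P_m^\pm=\sqrt{1+\xi_1^2}\mp ib,\qquad b=\sqrt{(1-|S^-|^2)/2}.
\end{equation}

We check that it is admissible if $|S^-|$ is small and $|\xi_1|\neq|\xi_2|$. The angular momentum is $2\im(\bar zP)$. It equals $2b(\pm\xi_1-\xi_2)$ for the bound satellite, which is small and nonzero, and it is nonzero for the messenger. This gives (a). The two vectors $P_m^\pm-P_b^\pm=\sqrt{1+\xi_1^2}-\xi_2\mp2ib$ are not parallel, which gives (c).

Along the bound orbits $|\re z|\leq|S^-|$, while along the orbit of the messenger $\re z=\sinh(s+\operatorname{arsinh}\xi_1)$. So a second meeting could only occur at a time $O(|S^-|)$. This is impossible, because the relative velocity at the collision is bounded away from zero and the accelerations near it are bounded. This gives (b).

For (d), take a tangent vector that annihilates $(E^-,S^-,w^-,w^+)$. Along it, \eqref{EqPm} and \eqref{EqPb} hold to first order with $u^\pm=1$ and $\theta=0$. By \eqref{EqShape}, so do the relations $S^-=z_1+i\re P_b^-$ and $|S^-|^2+2z_2^2=1$. Hence all the variations vanish.

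\medskip
{\bf Step 2.} {\it The shape map.}

Let $\eta$ be a small parameter of either sign. Suppose that $u^\pm$ and $\omega^\pm$ depend smoothly on $\eta$, equal $1$ at $\eta=0$, and satisfy the energy relation. Write
$$\omega^+-\omega^-=\eta c+O(\eta^2),\qquad u^--\omega^-=\eta e+O(\eta^2).$$
Then also $u^+-u^-=\eta c+O(\eta^2)$. By (d), the exchange near \eqref{EqBase} depends smoothly on $(S^-,\eta)$.

Put $g(\xi)=\xi^2/\sqrt{1+\xi^2}$. From \eqref{EqPm} we get $\re\Delta=\eta c\,g(\xi_1)+O(\eta^2)$, and hence
$$\zeta_1^+-\zeta_1^-=\eta c\,\big(\xi_1-ig(\xi_1)\big)+O(\eta^2).$$
By \eqref{EqPb} and $\theta=O(\eta)$, the argument of $\zeta_2$ increases by
$$\arctan\frac{u^++\theta}{\omega^-}+\arctan\frac{u^--\theta}{\omega^+}=\frac\pi2+\eta e+O(\eta^2).$$
Therefore
\begin{equation}\label{EqSmap}
S^+=-i\Big[S^-+\eta c\,\big(\xi_1-ig(\xi_1)\big)-i\eta eS^-\Big]+O(\eta^2).
\end{equation}

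Compose four such maps, with coefficients $(c_j,e_j)$ for $j=0,1,2,3$, and put $D=\sum e_j$. The composition is $S\mapsto S+\eta\,\Xi(S)+O(\eta^2)$, with a remainder that is smooth in $S=\xi_1+i\xi_2$, where
\begin{align*}
\re\Xi&=(c_0+c_2)\xi_1+(c_1-c_3)g(\xi_2)+D\xi_2,\\
\im\Xi&=(c_1+c_3)\xi_2+(c_2-c_0)g(\xi_1)-D\xi_1.
\end{align*}

Fix a small $S_*=\xi_1+i\xi_2$ with $0<\xi_1<\xi_2$. The exchanges \eqref{EqBase} at the four shapes $(-i)^jS_*$ are admissible. Since $\xi_2g'(\xi_2)>g(\xi_2)$, we may define
$$B=\frac{\xi_1}{\xi_2g'(\xi_2)-g(\xi_2)},\qquad D=-Bg'(\xi_2)\neq0,$$
and choose the $c_j$ so that
$$c_0+c_2=1,\qquad c_1+c_3=-1,\qquad c_1-c_3=B,\qquad c_2-c_0=\frac{\xi_2+D\xi_1}{g(\xi_1)}.$$
Then $\Xi(S_*)=0$, and the derivative of $\Xi$ at $S_*$ is triangular with diagonal entries $1$ and $-1$. By the implicit function theorem, for small $\eta\neq0$ the composition has a fixed point near $S_*$, with eigenvalues $1\pm\eta+O(\eta^2)$. This holds for any choice of the $e_j$ with sum $D$.

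\medskip
{\bf Step 3.} {\it The speeds.}

Since $\sum c_j=0$, there is a $4$-periodic sequence $b_j$ of mean zero with $b_j-b_{j-1}=c_j$. Put $\omega_{2j}=1+\eta b_j$ and
$$\begin{cases}\omega_{2j+1}=\omega_{2j},\quad 2\gamma=1-\eta D/2&\text{in the five-body model},\\ \omega_{2j+1}=0,\quad 2\gamma=-\eta D/2&\text{in the four-body model.}\end{cases}$$
Define $E_n=-\omega_n^2/2$ and $u_n^2=\omega_n^2+\omega_{n-1}^2-2\gamma$. These have period $p=8$. They satisfy the energy relation at each binary, and $u_n=u_{n-1}$ at the mirror.

At an event $n$ at a binary, $(u^-)^2-(\omega^-)^2=\omega_{n-1}^2-2\gamma$. So the coefficient $e$ equals $b_{\lfloor(n-1)/2\rfloor}+D/4$ in the five-body model, and $D/4$ in the four-body model. In both cases its sum over four consecutive visits to the same binary is $D$. Step 2 then provides admissible exchanges that satisfy conditions (1), (2) and (4) of Definition \ref{DefCycle}.

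In the five-body model, $\gamma$ is close to $\frac12$ and $u_n$ is close to $1$, so (3) holds. Moreover,
$$\frac{\langle u\rangle}{\langle1/u\rangle}-2\gamma=\eta D+O(\eta^2).$$
The cycle is thus fast if $\eta D>0$ and slow if $\eta D<0$. In the four-body model we take $\eta D<0$. Then $\gamma$ is small and positive, so (3) holds and the cycle is fast. This completes the proof of Proposition \ref{PropCycle}. \qed

\appendix
\section{The swept angle}\label{App}
We prove Lemma \ref{LmAngle}. Put $b=1-\al/2$, and use $s=(r/|x|)^b$ as the variable of integration. The integrals of energy and angular momentum give
$$\Phi(\nu)=\frac2b\int\frac{ds}{\sqrt{1-s^2+(1-\nu)(s^{-\al/b}-1)}},$$
where the integral is over the part of $(0,1)$ on which the radicand is positive.

For $\nu\leq1$ this part is the whole interval, and the radicand decreases strictly with $\nu$. This gives monotonicity, continuity and the three stated values, as well as smoothness for $\nu<1$.

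For $\nu>1$ the radicand is concave in $s$, and it tends to $1-s^2$ as $\nu\downarrow1$. By concavity, for $\nu$ near $1$ it is at least a fixed multiple of the distance to the nearer endpoint of the interval of integration. So the integrands are uniformly integrable, and $\Phi(\nu)\to\pi/b=\Theta$.

On $(1,2/\al)$ the function $\Phi$ is analytic, since it is given by the return map to the pericenter. Linearization at the circular orbit shows that $\Phi\to2\pi/\sqrt{2-\al}$ as $\nu\to2/\al$. This limit differs from $\Theta$ unless $\al=1$, which completes the proof of (1).

For (2), the deflection of the velocity is $|\Phi(\nu)-\pi|$. By (1), it is a homeomorphism from $0<\nu<1$ onto $(0,\Theta-\pi)$ when $k>0$, and from $\nu<0$ onto $(0,\pi)$ when $k<0$. The pericenter data are recovered from
$$v^2=\frac{|w^\pm|^2}{1-\nu},\qquad r^\al=\frac{2k(1-\nu)}{\al\nu|w^\pm|^2},$$
together with a rotation and the sense of the motion. For $k<0$, these data converge as $\nu\to-\infty$, for either sense, to those of the head-on orbit. That orbit is collision-free and has deflection $\pi$. This proves (2). \qed

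\end{document}
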